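\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\Sk{\mathcal{S}}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[The density of states of percolation and random trees]
{A continuous part in the density of states of supercritical percolation and random trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Quantum percolation, Density of states, Random tree, Eigenvalue multiplicity}

\begin{abstract}
This paper concerns the limiting eigenvalue distribution of the adjacency matrix of bond percolation on $\Z^d$. This measure has a dense set of atoms, and it is purely atomic below the critical probability. The main result shows that it has a nontrivial continuous part in the whole supercritical phase, for every $d\ge2$. Bordenave, Sen and Vir\'ag proved this for $d=2$ by using planarity, and left the higher dimensions open. The same conclusion is obtained for uniform random trees. Both proofs compare the ranks of eigenspaces restricted to sparser and sparser sets of vertices.
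\end{abstract}

\maketitle

\section{Introduction}

The problem treated here comes from the physics of disordered solids. De Gennes, Lafore and Millot \cite{glm} described an electron in an alloy by the adjacency operator of a randomly diluted lattice, a model now called {\em quantum percolation}. Its most basic observable is the {\em density of states}, the limit of the eigenvalue distributions in large boxes. Finite clusters give atoms to this measure. So does the infinite cluster, since it carries finitely supported eigenfunctions \cite{ke}, and the atoms are dense in the spectrum \cite{ccfst,v}.

It is then natural to ask whether the atoms exhaust the mass. Bordenave, Sen and Vir\'ag \cite{bsv} showed that they do not for supercritical bond percolation on $\Z^2$, for supercritical Erd\H{o}s--R\'enyi graphs, and for unimodular random trees with at least two ends. Their work leaves open two basic cases. One is percolation on $\Z^d$ with $d\ge3$, where planarity is not available. The other is the uniform random tree, whose local limit has only one end.

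In this paper, we prove that a continuous part exists in both cases. For percolation the result holds for every $d\ge 2$ and every $p>p_c$.

Our argument has points in common with the way Hiraoka and Tsunoda \cite{ht} treat Betti numbers of random cubical sets. The dimension of a kernel changes by at most one when a cell is added, so it is nearly additive in space. Finer comparisons are made through the rank of the quotient of two nested kernels, and positivity comes from local patterns of positive probability. We carry near additivity (Lemma \ref{atoms}) and local patterns over to the kernel of $\la-A$, where $A$ is the adjacency matrix. By itself near additivity controls one $\la$ at a time, whereas we have to sum over infinitely many atoms. The new step (Proposition \ref{key}) bounds the quotient ranks for all $\la$ together. It says that a set of vertices carrying random pendant trees sees hardly more eigenvectors than a suitably placed sparser set does. The losses are summable over scales. Hence sets of arbitrarily small density see a fixed fraction of the spectrum, which is impossible for a purely atomic limit.

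Let us comment on related work and on the origin of our tools. The convergence of atoms (Lemma \ref{atoms}) is known, see \cite{atv,lmv,v}. The use of a unique shortest matching to show that a minor is nonzero follows the minimal path matchings of \cite{bsv}. There the paths must cover a positive fraction of the vertices, while here they may be very sparse. The rank $r_G(I)$ below is the controllability rank of linear systems theory (see \cite{go} for graphs). The matrix in the proof of Proposition \ref{key} is Rosenbrock's system matrix \cite{r}, whose zeros are classically known to be unaffected by feedback. Lemma \ref{iso} is a relative of the Schwartz--Zippel lemma with multiplicities \cite{dkss}. Atoms of random trees are studied in \cite{bes,s}. Absolutely continuous spectrum is known for some supercritical Galton--Watson trees \cite{ab}, and has been announced for the Anderson model on $\Z^d$, $d\ge3$, with a weak uniformly distributed potential \cite{oa}. These results do not apply to our models. To our knowledge, for $d\ge3$ a continuous part was not previously known at any $p<1$.

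Section \ref{sec:model} defines the models and states the results. Section \ref{sec:crit} proves a general criterion for a continuous part. We verify it for percolation in Section \ref{sec:perc} and for trees in Section \ref{sec:tree}. Section \ref{sec:concl} lists some questions that remain.

\section{Model and main results}\label{sec:model}

\subsection{Eigenspaces and spectral measures}
Let $G=(V,E)$ be a finite simple graph with $N$ vertices. We write $A_G$ for its adjacency matrix, $\dist$ for its graph distance, and $\{\delta_x\}_{x\in V}$ for the standard basis of $\R^V$. For $\la\in\R$ and $I\subset V$, set
\begin{equation*}
Z_\la(G)=\ker(\la-A_G),\qquad Z_\la(G;I)=\{\psi\in Z_\la(G):\psi|_I=0\}.
\end{equation*}
The probability measure $\mu_G$ gives mass $N^{-1}\dim Z_\la(G)$ to each $\la$.

The {\em continuous part} of a probability measure $\mu$ on $\R$ is what remains after its atoms are removed. Its mass is $1-\sum_\la\mu(\{\la\})$.

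\subsection{Random graphs}
Our first model is bond percolation on $\Z^d$, $d\ge2$. Each nearest-neighbor edge is open with probability $p$, independently of the others, and $p_c=p_c(d)$ denotes the critical probability. Let $A$ be the adjacency operator of the graph of open edges, acting on $\ell^2(\Z^d)$. The density of states is
\begin{equation*}
\mu_p(\,\cdot\,)=E\big[\langle\delta_0,\mathbf 1_{(\cdot)}(A)\delta_0\rangle\big].
\end{equation*}
Let $G_n$ be the graph of open edges on $\La_n=[0,2^n)^d\cap\Z^d$. Counting closed walks shows that the moments of $E[\mu_{G_n}]$ converge to those of $\mu_p$. Hence $E[\mu_{G_n}]\to\mu_p$ weakly.

For the second model, let $\xi$ be a random nonnegative integer such that
\begin{equation}\label{off}
E[\xi]=1,\qquad E[e^{t\xi}]<\infty\ \text{ for some }t>0,\qquad P(\xi=k)>0\ \text{ for }0\le k\le3.
\end{equation}
Let $T$ be the Galton--Watson tree with offspring law $\xi$, and let $T_n$ be $T$ conditioned to have $n$ vertices. The Poisson law gives the uniform labelled tree, and the geometric law gives the uniform plane tree. By \cite{a,bes}, $\mu_{T_n}$ converges weakly in probability to a non-random probability measure $\mu_\xi$. In particular $E[\mu_{T_n}]\to\mu_\xi$ weakly.

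\subsection{Examples}
The following examples indicate the obstacles.

\begin{example}
Join a vertex to the roots of two copies of a finite rooted graph $F$. Put an eigenvector of $F$ on one copy, its negative on the other, and zero elsewhere. The result is an eigenvector of the whole graph. Such patterns occur with positive density in both models (for $0<p<1$), and they produce atoms.
\end{example}

\begin{example}
An infinite connected graph need not produce a continuous part. The canopy tree \cite{aw}, which has one end, and a Cayley graph of the lamplighter group \cite{gz} have purely atomic densities of states.
\end{example}

\begin{example}
In the cycle with consecutive vertices $x,y,x',y'$, two disjoint paths join $\{x,x'\}$ to $\{y,y'\}$. Yet the corresponding $2\times2$ minor of $(z-A)^{-1}$ vanishes identically, since the two matchings cancel. Planarity excludes this cancellation for the left-right crossings of a square used in \cite{bsv}. Nothing excludes it for crossings of a cube.
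\end{example}

\subsection{Main results}
If all clusters are finite, and in particular if $p<p_c$, then $\mu_p$ is carried by the countable set $\mathbb A$ of eigenvalues of finite graphs. Our first result shows that the supercritical phase is different.

\begin{theorem}\label{perc}
Let $d\ge2$ and $p>p_c(d)$. Then $\mu_p$ has a nontrivial continuous part, that is,
\begin{equation*}
\sum_{\la\in\R}\mu_p(\{\la\})<1 .
\end{equation*}
\end{theorem}

This has a direct consequence for the operator itself.

\begin{corollary}
Let $d\ge2$ and $p>p_c(d)$. Almost surely, the finitely supported eigenfunctions on the infinite cluster $\mathcal C_\infty$ do not span a dense subspace of $\ell^2(\mathcal C_\infty)$.
\end{corollary}

\begin{proof}
Let $\Pi=\mathbf 1_{\R\setminus\mathbb A}(A)$. Theorem \ref{perc} gives $E[\langle\delta_0,\Pi\delta_0\rangle]>0$, so $\Pi\ne0$ almost surely by ergodicity. A finitely supported eigenfunction has its eigenvalue in $\mathbb A$, and is therefore orthogonal to the range of $\Pi$. In particular, functions in this range vanish on all finite clusters, so they belong to $\ell^2(\mathcal C_\infty)$.
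\end{proof}

Our second result concerns trees.

\begin{theorem}\label{tree}
Under \eqref{off}, $\mu_\xi$ has a nontrivial continuous part. In particular, the limiting eigenvalue distributions of uniform labelled trees and of uniform plane trees are not purely atomic.
\end{theorem}

\section{A criterion for a continuous part}\label{sec:crit}

We first use near additivity to reduce the problem to finite graphs. Let $G_n$ be random graphs with non-random numbers $N_n$ of vertices. Call the sequence {\em hyperfinite} if for each $\ep>0$ there is $k$ such that, for all large $n$, one can always delete at most $\ep N_n$ vertices from $G_n$ and leave components with at most $k$ vertices.

\begin{lemma}\label{atoms}
If $(G_n)$ is hyperfinite and $E[\mu_{G_n}]\to\mu$ weakly, then $E[\mu_{G_n}(\{\la\})]\to\mu(\{\la\})$ for every $\la\in\R$.
\end{lemma}

\begin{proof}
Given $\ep$, take $k$ as above. Choose $\eta>0$ such that no graph with at most $k$ vertices has an eigenvalue in $(\la-\eta,\la)$ or in $(\la,\la+\eta)$. By Cauchy interlacing, deleting a vertex changes the number of eigenvalues in an interval by at most one. Thus each of the two intervals has $\mu_{G_n}$-mass at most $\ep$ for large $n$, and
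\begin{equation*}
\mu(\{\la\})\le\liminf_n E[\mu_{G_n}((\la-\eta,\la+\eta))]\le\liminf_n E[\mu_{G_n}(\{\la\})]+2\ep .
\end{equation*}
Weak convergence also gives $\limsup_nE[\mu_{G_n}(\{\la\})]\le\mu(\{\la\})$.
\end{proof}

For a set $I$ of vertices of a finite graph $G$, define
\begin{equation*}
K_G(I)=\operatorname{span}\{A_G^k\delta_x:x\in I,\ k\ge0\},\qquad r_G(I)=\dim K_G(I).
\end{equation*}
The rank $r_G(I)$ is increasing in $I$. The orthogonal complement of $K_G(I)$ is the largest $A_G$-invariant space of functions vanishing on $I$, namely $\bigoplus_\la Z_\la(G;I)$. Therefore
\begin{equation}\label{rank}
r_G(I)=N-\sum_\la\dim Z_\la(G;I)=\sum_\la\dim\frac{Z_\la(G)}{Z_\la(G;I)} .
\end{equation}

\begin{lemma}\label{basic}
Let $G$ have $N$ vertices and let $I$ be a set of vertices.
\begin{enumerate}
\item For every finite $\Sigma\subset\R$, we have $N\mu_G(\Sigma)\le N-r_G(I)+|\Sigma||I|$.
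\item Let $R$ be a positive integer. If the points of $I$ are at mutual distances greater than $2R$, and each of them has some vertex at distance $R$, then $r_G(I)\ge R|I|$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), sum $\dim Z_\la(G)\le\dim Z_\la(G;I)+|I|$ over $\la\in\Sigma$ and use \eqref{rank}. For (2), note that $A_G^k\delta_x$ is positive at distance $k$ from $x$ and vanishes at larger distances. Hence these vectors, for $x\in I$ and $0\le k\le R$, are linearly independent.
\end{proof}

We now introduce the local patterns. For $\ell\ge1$ and $b\in\{0,1\}^\ell$, the {\em comb} $F_b$ of {\em order} $\ell$ is the path $a_1,\dots,a_{4\ell+1}$ together with one leaf, called a {\em tooth}, attached to $a_{4i-2b_i}$ for each $1\le i\le\ell$. It has $5\ell+1$ vertices and its root is $a_1$. Put
\begin{equation*}
g_b(z)=\langle\delta_{a_1},(z-A_{F_b})^{-1}\delta_{a_1}\rangle,\qquad \kappa_\ell=(5\ell+1)4^\ell .
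\end{equation*}

\begin{lemma}\label{comb}
There is a set $\Xi_\ell\subset\R$ with at most $\kappa_\ell$ points such that, if $\la\notin\Xi_\ell$, then $\la$ is not an eigenvalue of any comb of order $\ell$, and the $2^\ell$ numbers $g_b(\la)$ are distinct.
\end{lemma}

\begin{proof}
Let $\tau_k\in\{0,1\}$ be the number of teeth at $a_k$. Let $f_k(z)$ be the diagonal resolvent entry at $a_k$ of the subtree rooted at $a_k$, so that $f_1=g_b$. For $k\le4\ell$, the Schur complement formula gives
\begin{equation*}
1/f_k(z)=z-\tau_k/z-f_{k+1}(z).
\end{equation*}
Since $zf_{k+1}(z)\to1$ as $z\to\infty$, the function $f_k$ determines $\tau_k$, and then $f_{k+1}$. Hence the rational function $g_b$ determines $b$.

For $b\ne b'$, the difference $g_b-g_{b'}$ is thus nonzero, and it has at most $2(5\ell+1)$ zeros. Let $\Xi_\ell$ consist of the real zeros of these differences and the eigenvalues of the combs. Its size is at most $(5\ell+1)\big(2^\ell(2^\ell-1)+2^\ell\big)=\kappa_\ell$.
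\end{proof}

For a finite set $J$, a subspace $W\subset\R^J\times\R^J$ is {\em isotropic} if $\langle u,v'\rangle=\langle u',v\rangle$ for all $(u,v),(u',v')\in W$.

\begin{lemma}\label{iso}
Let $W\subset\R^J\times\R^J$ be isotropic. Let $(t_y)_{y\in J}$ be independent real random variables, none of which has an atom of mass greater than $\ep$. Then
\begin{equation*}
E\big[\dim\{(u,v)\in W: v_y=t_yu_y\text{ for all }y\in J\}\big]\le\ep\dim W .
\end{equation*}
\end{lemma}

\begin{proof}
We use induction on $|J|$, the empty case being trivial. Fix $y\in J$. Let $W_0$ consist of the elements of $W$ whose coordinates other than $(u_y,v_y)$ are zero. It is an isotropic subspace of $\R\times\R$, so $\dim W_0\le1$.

Suppose that $W_0=0$, and condition on $t_y$. Forgetting $(u_y,v_y)$ is injective on $W\cap\{v_y=t_yu_y\}$. The image is isotropic, because $u_yv'_y=u'_yv_y$ on this subspace, and it has dimension at most $\dim W$. The induction hypothesis applied to the image gives the claim.

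Suppose that $W_0$ is a line. Pairing with a generator of $W_0$ shows that $(u_y,v_y)$ lies on this line for every $(u,v)\in W$. Hence $W=W_0\oplus W'$, where $W'$ is isotropic and its elements have $u_y=v_y=0$. The space in the statement splits accordingly. The line $W_0$ contributes a dimension for at most one value of $t_y$, and $W'$ contributes at most $\ep(\dim W-1)$ on average.
\end{proof}

Let $I$ and $J$ be disjoint sets of vertices. We say that $J$ is {\em tied} to $I$ if there is an injection $\pi:J\to I$ such that
\begin{equation}\label{tied}
\sum_{y\in J}\dist(y,\pi(y))<\sum_{y\in J}\dist(y,\sigma(y))
\end{equation}
for every bijection $\sigma:J\to\pi(J)$ other than $\pi$, and the left side is finite. The empty set is tied to every $I$. The next proposition is the main estimate of the paper.

\begin{proposition}\label{key}
Let $H$ be a finite graph in which $J$ is tied to $I$. Form $G$ by joining each $y\in J$ by an edge to the root of a new comb $F_{b(y)}$, where the $b(y)$ are independent and uniform on $\{0,1\}^\ell$. Then
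\begin{equation*}
E[r_G(I)]\ge(1-2^{-\ell})\,E[r_G(I\cup J)]-\kappa_\ell|J| .
\end{equation*}
\end{proposition}

\begin{proof}
Identify $\R^J$ with the functions on $H$ supported on $J$. For $\la\in\R$, define the non-random space
\begin{equation*}
W_\la=\big\{(\varphi|_J,v):\ \varphi\in\R^{V(H)},\ v\in\R^J,\ \varphi|_I=0,\ (\la-A_H)\varphi=v\big\}.
\end{equation*}
It is isotropic, because $\langle\varphi|_J,v'\rangle=\langle\varphi,(\la-A_H)\varphi'\rangle$ is symmetric in $\varphi$ and $\varphi'$. We claim that, for every choice of the combs,
\begin{equation}\label{zeros}
\sum_{\la\in\R}\dim W_\la\le r_H(I\cup J)\le r_G(I\cup J).
\end{equation}

Put $U=K_H(I\cup J)$, and define a linear map $M(z)$ of $U\times\R^J$ into itself by
\begin{equation*}
M(z)(\varphi,v)=\big((z-A_H)\varphi-v,\ (\varphi(\pi(y)))_{y\in J}\big).
\end{equation*}
The orthogonal projection onto $U$ commutes with $A_H$, fixes $\R^J$, and preserves the values of a function on $I\cup J$. Hence we may require $\varphi\in U$ in the definition of $W_\la$. This shows $\dim W_\la\le\dim\ker M(\la)$.

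The determinant of $M(z)$ is a polynomial of degree at most $\dim U$. For large $z$, the Schur complement formula gives
\begin{equation*}
\det M(z)=\det(z-A_H|_U)\,\det\big(\langle\delta_{\pi(y')},(z-A_H)^{-1}\delta_y\rangle\big)_{y',y\in J}.
\end{equation*}
As $z\to\infty$, the entry $\langle\delta_x,(z-A_H)^{-1}\delta_y\rangle$ is asymptotic to $z^{-\dist(x,y)-1}$ times the number of shortest paths from $x$ to $y$. It is zero if there is no path. By \eqref{tied}, the diagonal term of the last determinant has strictly higher order than every other term. So $\det M$ is not the zero polynomial.

If a basis of $\ker M(\la)$ is completed to a basis of $U\times\R^J$, the columns of $M(z)$ belonging to the kernel vectors are divisible by $z-\la$. Thus $\det M$ vanishes at $\la$ to order at least $\dim\ker M(\la)$. Summing over $\la$ gives the first inequality in \eqref{zeros}.

For the second, consider the restrictions to $H$ of the elements of $K_G(I\cup J)$. They form a space containing $\delta_x$ for all $x\in I\cup J$. This space is $A_H$-invariant, since $A_H(\psi|_H)-(A_G\psi)|_H\in\R^J$. It therefore contains $U$, and \eqref{zeros} follows.

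Now \eqref{rank} gives
\begin{equation*}
r_G(I\cup J)-r_G(I)=\sum_\la\Delta_\la,\qquad \Delta_\la=\dim\frac{Z_\la(G;I)}{Z_\la(G;I\cup J)} .
\end{equation*}
Here $\Delta_\la$ is the dimension of $\{\psi|_J:\psi\in Z_\la(G;I)\}$. In particular $\Delta_\la\le|J|$, so the points of $\Xi_\ell$ contribute at most $\kappa_\ell|J|$.

Let $\la\notin\Xi_\ell$ and $\psi\in Z_\la(G;I)$. On the comb attached to $y$, the eigenvalue equation reads $(\la-A_{F_{b(y)}})\psi=\psi(y)\delta_{a_1}$. So the value of $\psi$ at the root of this comb is
\begin{equation*}
v_y=g_{b(y)}(\la)\,\psi(y).
\end{equation*}
On $H$, the equation reads $(\la-A_H)(\psi|_H)=v$. Hence $(\psi|_J,v)\in W_\la$. By Lemma \ref{comb}, we may apply Lemma \ref{iso} with $t_y=g_{b(y)}(\la)$ and $\ep=2^{-\ell}$. This yields $E[\Delta_\la]\le2^{-\ell}\dim W_\la$. Moreover $\Delta_\la=0$ for every choice of the combs if $W_\la=0$. Summing over the finitely many remaining $\la$ and using \eqref{zeros} proves the proposition.
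\end{proof}

We next iterate this estimate over scales. Call a random finite graph $G$ {\em decorated} if it comes with a $\sigma$-field $\Sk$ and the following $\Sk$-measurable data: a graph called the {\em skeleton}, a set of its vertices called {\em sockets}, and an order for each socket. We require that, given $\Sk$, the graph $G$ is obtained from the skeleton by attaching to each socket an independent uniform comb of that order, up to an isomorphism fixing the sockets. Distances between sockets are then $\Sk$-measurable. From now on we set
\begin{equation*}
\ell_j=\lceil\sqrt j\,\rceil .
\end{equation*}

\begin{proposition}\label{crit}
There is an absolute constant $j_*$ with the following property. Let $(G_n)$ be a hyperfinite sequence of decorated graphs with $E[\mu_{G_n}]\to\mu$ weakly. Fix integers $d\ge1$ and $j_0\ge j_*$. Suppose that for every $j_1>j_0$ and all large $n$ there are $\Sk$-measurable sets $I_j$ of sockets of order $\ell_j$, $j_0\le j\le j_1$, satisfying the following conditions:
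\begin{itemize}
\item[(A)] Sparsity: $|I_j|\le2^{-dj}N_n$.
\item[(B)] Linking: for $j<j_1$, the set $I_j\setminus I_{j+1}$ can be partitioned into $j^3$ possibly empty sets, each tied to $I_{j+1}$.
\item[(C)] Initial rank: $E[r_{G_n}(I_{j_0})]\ge2^{-dj_0+j_0/4}N_n$.
\end{itemize}
Then the continuous part of $\mu$ has mass at least $2^{-dj_0}$.
\end{proposition}

\begin{proof}
Since $\kappa_{\ell_j}=e^{O(\sqrt j)}$, we can choose $j_*$ such that all $j_0\ge j_*$ satisfy
\begin{equation}\label{jstar}
\sum_{j\ge j_0}j^32^{-\ell_j}\le\frac12,\qquad
\sum_{j\ge j_0}\kappa_{\ell_j}2^{-(j-j_0)}\le\frac12\,2^{j_0/4}-1 .
\end{equation}
Write $r=r_{G_n}$. Fix $j<j_1$ and choose the partition $J_1,\dots,J_{j^3}$ in (B) in an $\Sk$-measurable way. For each $k$, condition on $\Sk$ and on all combs except those at $J_k$. Then apply Proposition \ref{key} with $J=J_k$ and $I=I_{j+1}\cup J_1\cup\dots\cup J_{k-1}$. Taking expectations and chaining these inequalities, we obtain
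\begin{equation*}
E[r(I_{j+1})]\ge(1-2^{-\ell_j})^{j^3}E[r(I_j)]-\kappa_{\ell_j}2^{-dj}N_n ,
\end{equation*}
where we used (A) and the monotonicity of $r$. By \eqref{jstar} and (C),
\begin{equation*}
E[r(I_{j_1})]\ge\frac12E[r(I_{j_0})]-\Big(\frac12\,2^{j_0/4}-1\Big)2^{-dj_0}N_n\ge2^{-dj_0}N_n .
\end{equation*}
For any finite $\Sigma\subset\R$, Lemma \ref{basic}(1) now gives
\begin{equation*}
E[\mu_{G_n}(\Sigma)]\le1-2^{-dj_0}+|\Sigma|2^{-dj_1}.
\end{equation*}
Let $n\to\infty$, using Lemma \ref{atoms}, and then let $j_1\to\infty$. We get $\mu(\Sigma)\le1-2^{-dj_0}$. Since $\Sigma$ is an arbitrary finite set, this proves the proposition.
\end{proof}

\section{Supercritical percolation}\label{sec:perc}

This section contains the proof of Theorem \ref{perc}. For $p=1$, the Fourier transform shows that $\mu_p$ is absolutely continuous, so we fix $p\in(p_c,1)$. The positive constants $c$ and $C$ depend only on $d$ and $p$.

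We need three known facts. The first two are in \cite[Chapters 8 and 11]{g}. The third is due to Antal and Pisztora \cite[Theorem 1.1]{ap}.

\begin{theorem}\label{input}
Let $d\ge2$ and $p>p_c$.
\begin{enumerate}
\item There is almost surely a unique infinite cluster $\mathcal C_\infty$.
\item The probability that the cluster of $0$ is finite and reaches $\ell^\infty$-distance $h$ from $0$ is at most $Ce^{-ch}$.
\item There is $\rho\ge1$ such that $P(\rho|x|_1<\dist(0,x)<\infty)\le Ce^{-c|x|_1}$ for all $x\in\Z^d$, where $\dist$ is the distance along open edges.
\end{enumerate}
\end{theorem}

We first reserve disjoint places for the combs. A {\em slot} of order $\ell\ge1$ is a point of
\begin{equation*}
10\ell\,\Z\ \times\ 10\cdot2^\ell(2\Z+1)\ \times\ (10\Z)^{d-2}.
\end{equation*}
The second coordinate of a slot determines its order. To a slot $y$ of order $\ell$ we assign the lattice boxes
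\begin{equation*}
Q_y=y+[1,4\ell+2]\times[-2,2]^{d-1},\qquad D_y=y+[0,4\ell+3]\times[-3,3]^{d-1}.
\end{equation*}
The boxes $D_y$ of all slots are pairwise disjoint. Embed $F_b$ in $Q_y$ by putting $a_k$ at $y+ke_1$, and a tooth of $a_k$ at $y+ke_1+e_2$. The slot $y$ is a {\em socket} if, for some $b$, the open edges with an endpoint in $Q_y$ are exactly the edges of $F_b$ and the edge $\{y,a_1\}$.

These $2^\ell$ patterns have the same number of open edges, so they are equally likely. Changing $b$ only exchanges teeth with isolated vertices. It does not affect which slots are sockets, which slots lie in $\mathcal C_\infty$, or the distances between slots.

The sockets of $G_n$ are those with $D_y\subset\La_n$. Reset $b$ to $0$ at each of them, and let $\Sk$ be generated by the resulting configuration on $\Z^d$. Restricting this configuration to $\La_n$ and deleting these combs gives a skeleton which makes $G_n$ decorated. The sequence $(G_n)$ is hyperfinite, as one sees by deleting the vertices with a coordinate divisible by a large integer.

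A {\em cube of level} $j$ is a set $B=2^j(w+[0,1)^d)$ with $w\in\Z^d$. Its parent $B^+$ is the cube of level $j+1$ containing it. Its {\em core} is the set of lattice points within $\ell^\infty$-distance $2^{j-4}$ of its center. Let $y(B)$ be the lexicographically first socket of order $\ell_j$ that lies in the core and in $\mathcal C_\infty$, if there is one. Put $L=2d\rho$. We call $B$ {\em good} if $y(B)$ and $y(B^+)$ exist and
\begin{equation*}
\dist(y(B),y(B^+))\le L2^j .
\end{equation*}

\begin{lemma}\label{good}
For all large $j$, every cube of level $j$ is good with probability at least $1-2^{-j}$.
\end{lemma}

\begin{proof}
Let $y$ be a slot of order $\ell$. The shell $D_y\setminus Q_y$ is connected and contains $y$. With probability at least $P(0\in\mathcal C_\infty)$, some vertex of the shell starts an infinite open path that uses no edge with both endpoints in $D_y$. Independently, with probability at least $e^{-C\ell}$, all edges of the shell are open and $y$ is a socket. Hence
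\begin{equation}\label{plant}
P(y\text{ is a socket and }y\in\mathcal C_\infty)\ge e^{-C\ell}.
\end{equation}

Let $B$ have level $j$ and put $h=\lceil2^{j/2}\rceil$. For large $j$, the core of $B$ contains at least $2^{j/4}$ slots of order $\ell_j$ at mutual $\ell^\infty$-distances greater than $2h$. For each of them, consider the event that it is a socket and that its cluster reaches $\ell^\infty$-distance $h$. This event depends only on the edges in the box of radius $h$ around the slot, so these events are independent. By \eqref{plant} and Theorem \ref{input}(2), the probability that $y(B)$ does not exist is at most
\begin{equation*}
\exp(-2^{j/4}e^{-C\ell_j})+C2^{dj}e^{-ch}.
\end{equation*}
The same bound at level $j+1$ applies to $B^+$.

The $\ell^1$-distance between a point in the core of $B$ and a point in the core of $B^+$ lies between $2^{j-2}$ and $d2^{j+1}$. By Theorem \ref{input}(1) and (3), outside an event of probability $C4^{dj}e^{-c2^j}$, every such pair of points of $\mathcal C_\infty$ is joined by an open path of length at most $L2^j$. All these error probabilities are $o(2^{-j})$.
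\end{proof}

\begin{proof}[Proof of Theorem \ref{perc}]
Fix an integer $q>L+3$. Take $j_0\ge j_*$ large, so that $q^d\le j_0^3$ and Lemma \ref{good} applies to all $j\ge j_0$. Let $j_1>j_0$.

We retain a cube $B$ of level $j_1$ if $y(B)$ exists and $B$ is at $\ell^\infty$-distance greater than $L2^{j_1}$ from $\Z^d\setminus\La_n$. For $j_0\le j<j_1$, we retain a cube of level $j$ if it is good and its parent is retained. Define
\begin{equation*}
I_j=\{y(B):B\text{ is a retained cube of level }j\}.
\end{equation*}
These are $\Sk$-measurable sets of sockets of $G_n$, and (A) is clear.

To check (B), color the cube $2^j(w+[0,1)^d)$ by the class of $w$ in $(\Z/q\Z)^d$. This uses $q^d\le j^3$ colors. Put $\pi(y(B))=y(B^+)$. For a retained cube $B$, a shortest open path from $y(B)$ to $y(B^+)$ stays in $\La_n$, so their distance in $G_n$ is at most $L2^j$. If $B'\ne B$ is a retained cube of the same level and color, then
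\begin{equation*}
|y(B)-y(B'^+)|_\infty\ge(q-1)2^j-2^{j+1}>L2^j .
\end{equation*}
Thus $\pi$ is injective on each color class, and each point of the class is strictly closer to its own image than to the other images. This implies \eqref{tied}.

Finally we check (C). Apart from a fraction tending to zero as $n\to\infty$, the cubes of level $j_0$ in $\La_n$ are retained with probability at least $1-\sum_{j\ge j_0}2^{-j}\ge3/4$. Hence $E[|I_{j_0}|]\ge2^{-dj_0-1}N_n$ for large $n$. The points of $I_{j_0}$ lie in distinct cores, so their mutual distances exceed $2^{j_0-1}$. They belong to $\mathcal C_\infty$ and are at distance greater than $2^{j_0}$ from the complement of $\La_n$. Lemma \ref{basic}(2) with $R=2^{j_0-2}$ gives
\begin{equation*}
E[r_{G_n}(I_{j_0})]\ge2^{-dj_0+j_0-3}N_n\ge2^{-dj_0+j_0/4}N_n .
\end{equation*}
The theorem now follows from Proposition \ref{crit}.
\end{proof}

\section{Random trees}\label{sec:tree}

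This section contains the proof of Theorem \ref{tree}. Intervals in the depth-first order take the place of cubes. The positive constants $c$ and $C$ depend only on the law of $\xi$. We use two known estimates. The first is classical, see \cite{j}, and the second is due to Devroye and Janson \cite{dj}.

\begin{theorem}\label{gw}
Under \eqref{off}, the following hold for all $n,k\ge1$.
\begin{enumerate}
\item $P(T\text{ has }n\text{ vertices})\ge cn^{-3/2}$.
\item The expected number of pairs of vertices at distance $k$ in $T_n$ is at most $Cnk$.
\end{enumerate}
\end{theorem}

In a tree, the linking condition only requires that paths do not overlap too much.

\begin{lemma}\label{paths}
Let $I$ and $J$ be disjoint sets of vertices of a finite rooted tree, and let $\pi:J\to I$ be a map. Suppose that each vertex lies on at most $m$ of the paths $[y,\pi(y)]$, $y\in J$. Then $J$ can be partitioned into $m$ possibly empty sets, each tied to $I$.
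\end{lemma}

\begin{proof}
The top of a path is its vertex closest to the root. Order the paths by increasing depth of their tops. An earlier path that meets a given path contains the top of the given path. So greedy coloring divides the paths into $m$ classes of vertex-disjoint paths.

Let $J'\subset J$ correspond to one class. Then $\pi$ is injective on $J'$. Remove from the tree an edge of one path $[y,\pi(y)]$, $y\in J'$. The component containing $y$ has one more point of $J'$ than of $\pi(J')$. Hence, for every bijection $\sigma:J'\to\pi(J')$, some path $[y',\sigma(y')]$ uses this edge. The total length for $\sigma$ is therefore at least that for $\pi$. In case of equality the paths for $\sigma$ use no other edges, and vertex-disjointness forces $\sigma=\pi$.
\end{proof}

We view combs as plane trees in which each tooth is a first child. A vertex of $T_n$ is a {\em socket} of order $\ell$ if it has exactly three children, the first two are leaves, and the subtree of the third is a comb of order $\ell$. No vertex of a comb has three children. Hence the subtrees of distinct sockets are disjoint, and changing the comb at a socket neither creates nor destroys a socket.

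All combs of a given order have the same multiset of offspring numbers, and thus the same Galton--Watson weight. Let $T_n^0$ be obtained from $T_n$ by resetting $b$ to $0$ at every socket. Then $T_n$ is decorated, with $\Sk$ generated by $T_n^0$. Vertices outside the combs have the same depth-first indices, offspring numbers and mutual distances in $T_n$ and $T_n^0$.

The sequence $(T_n)$ is hyperfinite. Indeed, we may repeatedly delete a deepest vertex whose remaining subtree has more than $k$ vertices, and set its descendants aside. At most $n/k$ deletions leave components with at most $k$ vertices.

Number the vertices of $T_n^0$ by $1,\dots,n$ in depth-first order. A {\em block of level} $j$ is a set of indices $(w2^j,(w+1)2^j]\cap\Z$, $w\in\Z$, contained in $[1,n]$. The contour walk visits a vertex with $k$ children exactly $k+1$ times. Let $\gamma(B)$ be the part of the contour walk of $T_n^0$ between the first visits to the first and last vertices of $B$. It covers the path between any two vertices of $B$. Distinct blocks of the same level give disjoint time intervals.

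We call a block $B$ of level $j$ {\em good} if it contains at least $2^{15j/16}$ sockets of order $\ell_j$, and every vertex visited by $\gamma(B)$ has fewer than $j^2$ children.

\begin{lemma}\label{blocks}
For each sufficiently large $j$, with probability tending to one as $n\to\infty$, the blocks of level $j$ that are not good cover at most $2^{-j}n$ indices.
\end{lemma}

\begin{proof}
The offspring numbers $\xi_1,\dots,\xi_n$ of $T_n$ in depth-first order are independent copies of $\xi$ conditioned to encode a tree. By Theorem \ref{gw}(1), the conditioning event has probability at least $cn^{-3/2}$. So it suffices to prove exponentially small bounds in $n$ for the unconditioned sequence.

Fix the word of length $5\ell_j+4$ that encodes the subtree of a socket of order $\ell_j$ with $b=0$. In the code of a tree, each occurrence of this word starts at a socket. A block contains $\lfloor2^j/(5\ell_j+4)\rfloor$ disjoint places for the word, and each carries it independently with probability at least $e^{-C\ell_j}$. For large $j$, Chernoff's bound shows that a block has fewer than $2^{15j/16}$ occurrences with probability at most $4^{-j}$. Distinct blocks are independent. Hence, outside an event of exponentially small probability in $n$, such blocks cover at most $2\cdot4^{-j}n$ indices.

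The number of blocks that violate the condition on $\gamma(B)$ is at most
\begin{equation*}
\sum_{i=1}^n(\xi_i+1)\mathbf 1\{\xi_i\ge j^2\}.
\end{equation*}
By \eqref{off}, the summands have an exponential moment, and their mean is at most $8^{-j}$ for large $j$. The sum is thus at most $2\cdot8^{-j}n$ outside an event of exponentially small probability in $n$. These blocks then cover at most $2\cdot4^{-j}n$ indices as well. Since $4\cdot4^{-j}\le2^{-j}$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tree}]
We apply Proposition \ref{crit} with $d=1$. Take $j_0\ge j_*$ large and $j_1>j_0$. Retain a good block of level $j_1$. For $j_0\le j<j_1$, retain a block of level $j$ if it is good and lies in a retained block of level $j+1$.

For $j>j_0$, let $I_j$ consist of the first socket of order $\ell_j$ in each retained block of level $j$. To define $I_{j_0}$, let $X$ be the set of all sockets of order $\ell_{j_0}$ in retained blocks of level $j_0$, and put $R=\lfloor2^{j_0/2}\rfloor$. Say that two points of $X$ conflict if they lie in the same block of level $j_0$ or are at distance at most $2R$. Let $I_{j_0}$ be a largest subset of $X$ without conflicts, chosen by a fixed rule. All these sets are $\Sk$-measurable, and (A) holds.

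For $y\in I_j\setminus I_{j+1}$, let $B$ be the block of level $j+1$ containing $y$, and let $\pi(y)$ be the point of $I_{j+1}$ in $B$. The path $[y,\pi(y)]$ is covered by $\gamma(B)$, and each $B$ accounts for at most two paths. Since $B$ is good, the contour walk visits each vertex of this path at most $(j+1)^2$ times. So every vertex lies on at most $2(j+1)^2\le j^3$ paths, and Lemma \ref{paths} gives (B).

It remains to check (C). By Lemma \ref{blocks}, with probability tending to one the retained blocks of level $j_0$ cover at least
\begin{equation*}
n-2^{j_1}-\sum_{j=j_0}^{j_1}2^{-j}n\ge n/2
\end{equation*}
indices. In that case $|X|\ge2^{-j_0/16-1}n$. By Theorem \ref{gw}(2) and Markov's inequality, with probability at least $3/4$ the number $m$ of conflicting pairs is at most $C2^{j_0}n$. For large $n$, both events hold with probability at least $1/2$. Tur\'an's theorem then gives
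\begin{equation*}
|I_{j_0}|\ge\frac{|X|^2}{|X|+2m}\ge c\,2^{-9j_0/8}n .
\end{equation*}
In particular $|I_{j_0}|\ge2$ for large $n$. As the tree is connected, each point of $I_{j_0}$ then has a vertex at distance $R$. By Lemma \ref{basic}(2),
\begin{equation*}
E[r_{T_n}(I_{j_0})]\ge c\,2^{-5j_0/8}n,
\end{equation*}
where $c$ does not depend on $j_0$ or $j_1$. If $j_0$ was chosen large enough, this is at least $2^{-3j_0/4}n$, which is (C). The theorem follows from Proposition \ref{crit}.
\end{proof}

\section{Conclusions}\label{sec:concl}
We have proved that the density of states has a continuous part for supercritical bond percolation in every dimension $d\ge2$, and for uniform random trees. The argument counts eigenvalues on the whole real line, so it does not locate this part. We expect its support to be $[-2d,2d]$ for percolation and $\R$ for the uniform tree. Our lower bound on its mass is very small, and it would be interesting to find the true order as $p\downarrow p_c$. The method also gives no information on absolute continuity of the density of states, or on localization of eigenfunctions. Finally, the geometry of $\Z^d$ entered the proof mainly through the linking condition (B). A substitute for this condition would be the main step toward Theorem \ref{perc} on general Cayley graphs.

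\end{document}
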